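\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{claim}{}[section]
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{proposition}[claim]{Proposition}
\newtheorem{corollary}[claim]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[claim]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\wt}{\mathbin{\bar\otimes}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{Complete isomorphisms into preduals of $W^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Banach-Stone theorem for into complete isomorphisms, with no
restriction on the distortion. If the predual of a semifinite
$W^*$-algebra $M$ embeds completely isomorphically in the predual of a
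$W^*$-algebra $N$, then $M$ embeds *-isomorphically, with a normal
conditional expectation, in a corner of $N \wt B(H)$. We deduce that
certain II$_1$ factors are determined among all factors by the complete
isomorphism class of their predual. We also decide when two II$_\infty$
factors have completely isomorphic separable preduals, and show that
Kirchberg's QWEP passes to completely bounded linear images.
\end{abstract}

\maketitle

\section{Introduction.}

Theorems of Banach-Stone type recover an algebra from its linear
structure. Kadison \cite{Ka} did this for surjective isometries of
$C^*$-algebras. Holsztynski \cite{Hol} showed that an into isometry of
$C(K)$ spaces becomes a weighted homomorphism after restriction to a
suitable closed set, and Blecher and Hay \cite{BH} extended this to
complete isometries $T : A \to B$ between $C^*$-algebras. (See \cite{Mo}
for recent work on into isometries.) The homomorphism of \cite{BH} takes
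its values in $B^{**}$. When $A$ and $B$ are $W^*$-algebras it need not
yield any embedding of $A$ in $B$, even if $T$ is normal (Example
\ref{ex}). To obtain an embedding one works with preduals. The result
here is the following, due in this form to Junge, Ruan and Sherman
\cite{JRS}; see also Kirchberg \cite{Ki1}.

\begin{theorem} \label{jrs}
Let $M, N$ be $W^*$-algebras. A bounded linear map $T : M_* \to N_*$ is
a complete isometry if and only if
$$T^*(y) \; = \; E(yu), \qquad y \in N,$$
where $E : N \to M$ is a normal completely positive contraction which is
a left inverse of a 1-1 normal *-homomorphism $\pi : M \to N$, and
$u \in N$ satisfies $u^* u = \pi(1)$.
\end{theorem}

We ask what survives when `complete isometry' is weakened to `complete
isomorphism'. Ricard and Roydor \cite{RR} proved that a surjective
complete isomorphism of $W^*$-algebras whose distortion is very close to
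$1$ forces the algebras to be *-isomorphic. For large distortion a great
deal of information is known to be lost. All separable nuclear
$C^*$-algebras which are not of type I are completely isomorphic
\cite{Ki2}. So are all infinite dimensional injective factors with
separable predual \cite{CS1}, and so are the free group factors
\cite{Ar}, together with their preduals \cite{HRS}. On the other hand,
certain individual properties are preserved. Injectivity is one, by
theorems of Christensen and Sinclair \cite{CS2} and Pisier \cite{Pi1},
and the weak expectation property is another, by a theorem of Haagerup
(see \cite{Pi2}). Haagerup, Rosenthal and Sukochev \cite{HRS} showed
that the predual detects finiteness, and classified the separable
preduals of hyperfinite semifinite algebras. We know of no earlier
theorem which produces a homomorphism between general II$_1$ factors
from a complete isomorphism of large distortion.

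Our main result is that, for semifinite $M$, the maps $\pi$ and $E$ of
Theorem \ref{jrs} exist whatever the distortion, provided that $N$ is
amplified. Let us write
$$M \; \preceq \; N$$
if there are a Hilbert space $H$, a 1-1 normal *-homomorphism
$\pi : M \to N \wt B(H)$, not necessarily unital, and a normal
completely positive contraction $E : N \wt B(H) \to M$ with
$E \circ \pi = \mathrm{id}_M$. We prove in Theorem \ref{main}:

\smallskip

{\em If $M$ is semifinite, $N$ is arbitrary, and some completely bounded
map $M_* \to N_*$ is bounded below, then $M \preceq N$. In particular
$M_*$ then embeds completely isometrically in $(N \wt B(H))_*$.}

\smallskip

For II$_1$ factors the conclusion says that $M$ is a subfactor of an
amplification $N^t$. Thus the rigidity theory of II$_1$ factors applies
to the isomorphic theory of their preduals. We obtain the following.
\begin{itemize}
\item There are II$_1$ factors $M$ such that every factor $N$ with $N_*$
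completely isomorphic to $M_*$ is *-isomorphic to $M$ (Theorem
\ref{bs}). This is the Banach-Stone theorem with no bound on the
distortion. The factors concerned were constructed by Popa and Vaes
\cite{PV}.
\item Two II$_\infty$ factors with separable preduals have completely
isomorphic preduals exactly when each embeds in the other with a normal
conditional expectation (Corollary \ref{class}).
\item The exact value of the Cowling-Haagerup constant of a discrete
group is a complete isomorphism invariant of its Fourier algebra. There
are continuum many countable groups none of whose Fourier algebras
embeds completely isomorphically in another (Corollary \ref{fourier}).
\item A $C^*$-algebra which is a completely bounded linear image of a
QWEP $C^*$-algebra is QWEP (Corollary \ref{qwep}). Hence the completely
isomorphic version of Connes' embedding problem is equivalent to the
original one.
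\end{itemize}
We do not know if the main result holds when $M$ is of type III.

Here is the idea of the proof. Let $M$ be finite, with unitary group
$G$, and regard $T : M_* \to N_*$ as a function on $G$. If $G$ had an
invariant mean, then averaging inner products of translates of this
function would give an $N$-$M$-bimodule. Homomorphisms are found in this
way in the inverse theorems of Gowers and Hatami \cite{GH} and De
Chiffre, Ozawa and Thom \cite{DOT}. There is no invariant mean in our
situation. However, complete boundedness gives a factorization
$T(st) = \alpha(s) \beta(t)$, and we show that this makes a suitably
chosen mean behave as though it were invariant, once a singular part of
the function is discarded. The model for this step is the weak almost
periodicity of Herz-Schur multipliers, and Lemma \ref{prox} is the
familiar convexity argument behind the Ryll-Nardzewski theorem (cf.\
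\cite{Gl}). The same factorization then yields a central vector, by the
minimal norm argument of Popa's intertwining technique \cite{Po}. The
commutative prototype is the theorem of Kalton \cite{Kal}, closely
related to \cite{ES}, that an isomorphic embedding of $L^1$ in itself
has a nonzero atomic part. We construct the bimodule in Section 2, and
prove the results listed above in Section 3.

We close the introduction by fixing notation and recalling some standard
facts. Preduals carry their usual operator space structure, so that
$T : M_* \to N_*$ is completely bounded if and only if $T^* : N \to M$
is. `Bounded below' refers to the Banach space norms only, and is
equivalent to the surjectivity of $T^*$.

We write $L^p(N)$ for Haagerup's $L^p$ spaces; see \cite{Te,JX,JS} for
what follows. Their elements may be multiplied, and H\"older's
inequality holds. We identify $N_*$ with $L^1(N)$ by the pairing
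$\tr(yh)$. We have $\tr(ab) = \tr(ba)$ for conjugate exponents, and
$L^2(N)$ is a Hilbert space with $\langle a , b \rangle = \tr(b^* a)$. A
{\em density} is a positive element of $L^1(N)$ of norm one. When a
trace is given we use the usual tracial $L^p$ spaces instead. We shall
need these facts:
\begin{itemize}
\item [(F1)] If $a, b \in L^p(N)$ and $a a^* \leq b b^*$, then $a = bx$
for a contraction $x \in N$.
\item [(F2)] If $0 \leq h \leq k$ in $L^1(N)$, then
$h^{1/2} \leq k^{1/2}$ and
$\Vert k^{1/2} - h^{1/2} \Vert_2^2 \leq \Vert k - h \Vert_1$.
\item [(F3)] A positive element of support $1$ may be cancelled from
either side of an equation. If $d$ is a density of support $1$, then
$d^{1/4} N$ is dense in $L^4(N)$ and $d^{1/4} N d^{1/4}$ is dense in
$L^2(N)$. The entire elements for the modular group of $d$ form a weak*
dense *-subalgebra $N_a$ of $N$, and $d^{1/4} N_a = N_a d^{1/4}$.
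\item [(F4)] For such $d$, with modular operator $\Delta$, the space
$N d^{1/2}$ is a core for $\Delta^{1/2}$. For $y \in N$ we have
$\Delta^{1/2}(y d^{1/2}) = d^{1/2} y$ and
$\Delta^{1/4}(y d^{1/2}) = d^{1/4} y d^{1/4}$.
\end{itemize}

For a set $I$ with a distinguished point $0$ put
$N_I = N \wt B(\ell^2(I))$ and $e = 1 \otimes e_{00}$. We identify $N$
with $e N_I e$, and $L^p(N)$ with $e L^p(N_I) e$. One should think of
$e L^p(N_I)$ as a space of rows and of $L^p(N_I) e$ as a space of
columns. The commutant of the left action of $N$ on $e L^2(N_I)$
consists of the right multiplications by elements of $N_I$. Every normal
unital representation of $N$ is equivalent, for $I$ large enough, to the
left action on $e L^2(N_I) p$ for some projection $p \in N_I$. We
enlarge $I$ without comment whenever this is convenient.

\section{Preliminary results.}

Throughout this section $M$ is a $W^*$-algebra with a faithful normal
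tracial state $\tau$, and $N$ is any $W^*$-algebra. We regard $M$ as a
subspace of $L^2(M) \subset L^1(M) = M_*$. We write $G$ for the unitary
group of $M$, with the discrete topology.

\begin{lemma} \label{fact}
Let $T : M_* \to N_*$ be a nonzero completely bounded map.
\begin{itemize}
\item [(1)] There are bounded linear maps
$\alpha : L^2(M) \to e L^2(N_I)$ and $\beta : L^2(M) \to L^2(N_I) e$
such that $T(x x') = \alpha(x) \beta(x')$ for all $x, x' \in M$.
\item [(2)] There are a density $d \in L^1(N)$ and a constant $C$ such
that
\begin{equation} \label{dom}
|\tr(y T(x))| \; \leq \; C \Vert x \Vert_2 \,
\min \{ \Vert y d^{1/2} \Vert_2 , \Vert d^{1/2} y \Vert_2 \},
\qquad x \in M, \; y \in N.
\end{equation}
\item [(3)] If {\rm (\ref{dom})} holds for a density $d$ of support $1$,
then there is a linear map $\eta : M \to L^2(N)$ with
$\Vert \eta(x) \Vert_2 \leq 2C \Vert x \Vert_2$ and
$T(x) = d^{1/4} \eta(x) d^{1/4}$.
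\end{itemize}
\end{lemma}

\begin{proof}
(1) View $T^*$ as a normal completely bounded map into $B(L^2(M))$. By
the representation theorem for completely bounded maps \cite{Pau},
$T^* = V^* \sigma(\cdot) W$ for a representation $\sigma$ of $N$ and
bounded operators $V, W$. As $T^*$ is normal, $\sigma$ may be replaced
by its normal part. So we may take $\sigma$ to be the left action on
$e L^2(N_I)$. Then for $y \in N$,
$$\tr(y T(x x')) = \tau(T^*(y) x x') = \langle T^*(y) x , x'^* \rangle
= \tr( y \, W(x) V(x'^*)^* ).$$
Put $\alpha = W$ and $\beta(x) = V(x^*)^*$.

(2) Let $d$ be the normalization of
$\alpha(1) \alpha(1)^* + \beta(1)^* \beta(1)$. Apply the Cauchy-Schwarz
inequality to $T(x) = \alpha(1) \beta(x)$ and to
$T(x) = \alpha(x) \beta(1)$.

(3) Let $\Vert x \Vert_2 = 1$. By (\ref{dom}) the functional
$y d^{1/2} \mapsto \tr(y T(x))$ extends to a functional $\phi$ on
$L^2(N)$ of norm at most $C$. By (F4) we also have
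$|\phi(\zeta)| \leq C \Vert \Delta^{1/2} \zeta \Vert$ for all $\zeta$ in
the domain of $\Delta^{1/2}$. Let $P$ be the spectral projection of
$\Delta$ for $[0,1]$. Then for such $\zeta$,
$$|\phi(\zeta)| \leq C \Vert \Delta^{1/2} P \zeta \Vert
+ C \Vert (1-P) \zeta \Vert \leq 2 C \Vert \Delta^{1/4} \zeta \Vert .$$
Thus $|\tr(y T(x))| \leq 2C \Vert d^{1/4} y d^{1/4} \Vert_2$. Hence there
is a unique $\eta(x) \in L^2(N)$, of norm at most $2C$, with
$\tr(y T(x)) = \tr(d^{1/4} y d^{1/4} \eta(x))$ for all $y \in N$.
\end{proof}

For the rest of this section we fix a density $d \in L^1(N)$ of support
$1$, and set $\rho = d^{1/4}$. Call a linear map $f : M \to L^2(N)$ {\em
admissible} if it is bounded for the norm $\Vert \cdot \Vert_2$ on $M$,
and if there are bounded functions $\alpha : G \to e L^2(N_I)$ and
$\beta : G \to L^2(N_I) e$ such that
$$\rho \, f(st) \, \rho \; = \; \alpha(s) \beta(t), \qquad s, t \in G.$$
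The map $\eta$ of Lemma \ref{fact} is admissible. The admissible maps
form a vector space $\cF$, as one sees by concatenating rows and
columns. If $f \in \cF$ then $f(x \, \cdot \, x') \in \cF$ for
$x, x' \in G$, and so by linearity for all $x, x' \in M$. Also
$b f \in \cF$ for $b \in N_a$, by (F3).

We first replace the $L^2$ rows and columns by bounded ones.

\begin{lemma} \label{trunc}
Let $f \in \cF$ and $\epsilon > 0$. There are bounded functions
$a : G \to e N_I$ and $b : G \to N_I e$ such that
$F(s,t) = \rho \, a(s) b(t) \rho$ satisfies, for all $s, t \in G$:
\begin{itemize}
\item [(1)] $\Vert \rho \, (f(st) - F(s,t)) \, \rho \Vert_1
\leq \epsilon$,
\item [(2)] $\Vert F(s,t) \Vert_2^2 \leq
\langle f(st) , F(s,t) \rangle$,
\item [(3)] $\Vert F(s,t) \Vert_2^2 = \langle A(s) , B(t) \rangle$,
where $A(s) = a(s)^* \rho^2 a(s)$ and $B(t) = b(t) \rho^2 b(t)^*$ are
bounded functions from $G$ to $L^2(N_I)_+$.
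\end{itemize}
\end{lemma}

\begin{proof}
Let $C$ be a bound for the $L^2$ norms of $f, \alpha, \beta$ on $G$, and
let $\delta > 0$. Put
$$h_s = (d + \delta \, \alpha(s) \alpha(s)^*)^{1/4} \in L^4(N).$$
This has support $1$. We have $\rho^4 \leq h_s^4$, hence
$\rho^2 \leq h_s^2$, and also
$\alpha(s) \alpha(s)^* \leq \delta^{-1} h_s^4$. By (F1) there are
contractions $c_s, w_s \in N$, and $a(s) \in e N_I$ of norm at most
$\delta^{-1/2}$, such that
$$\rho^2 = c_s h_s^2, \qquad \rho = h_s w_s = w_s^* h_s, \qquad
\alpha(s) = h_s^2 a(s).$$
Cancelling $h_s$ in $c_s h_s^2 = \rho w_s^* h_s$ gives
$c_s h_s = \rho w_s^*$. So the positive contraction $k_s = w_s^* w_s$
satisfies the first of the identities
$$c_s \rho = \rho k_s, \qquad c_s \alpha(s) = \rho^2 a(s),$$
and the second is clear. By (F2),
$\Vert (1 - c_s) \rho^2 \Vert_2 = \Vert c_s (h_s^2 - \rho^2) \Vert_2
\leq C \delta^{1/2}$. Therefore
$$\Vert (1 - c_s) \rho \Vert_4^2
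= \Vert (1-c_s) \rho^2 (1-c_s)^* \Vert_2 \leq 2 C \delta^{1/2}.$$
Apply the same construction to $\beta(t)^*$ and take adjoints. This
gives contractions $c'_t \in N$, positive contractions $l_t \in N$, and
$b(t) \in N_I e$ of norm at most $\delta^{-1/2}$, with
$$\rho c'_t = l_t \rho, \qquad \beta(t) c'_t = b(t) \rho^2, \qquad
\Vert \rho (1 - c'_t) \Vert_4^2 \leq 2 C \delta^{1/2}.$$
Now
$$\rho \, k_s f(st) l_t \, \rho = c_s \, \rho f(st) \rho \, c'_t
= c_s \alpha(s) \beta(t) c'_t = \rho \, F(s,t) \, \rho .$$
By H\"older's inequality the norm in (1) is thus at most
$2C (2C \delta^{1/2})^{1/2}$, which is less than $\epsilon$ for small
$\delta$. Cancelling $\rho$ gives $F(s,t) = k_s f(st) l_t$. This implies
(2), because $\zeta \mapsto k_s \zeta l_t$ is a positive contraction on
the Hilbert space $L^2(N)$. Finally, (3) follows from the tracial
property of $\tr$.
\end{proof}

We call $F$ an {\em $\epsilon$-truncation} of $f$.

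A {\em mean} is a state $m$ of $\ell^\infty(G)$, and we write
$m(\varphi) = \int \varphi(t) \, dm(t)$. For $g \in G$ define means $gm$
and $mg$ by $(gm)(\varphi) = \int \varphi(gt) \, dm(t)$ and
$(mg)(\varphi) = \int \varphi(tg) \, dm(t)$. If $B$ is a bounded
function from $G$ to a Hilbert space, then $\widehat{B}(m)$ denotes its
weak integral. Fubini's theorem fails for means in general. However, it
holds for kernels of the form $\langle A(s) , B(t) \rangle$ with $A$ and
$B$ bounded, since both iterated integrals with respect to $dm'(s)$ and
$dm(t)$ are equal to $\langle \widehat{A}(m') , \widehat{B}(m) \rangle$.

A {\em left minimal set} is a minimal nonempty weak* closed convex set
of means invariant under all the maps $m \mapsto gm$. Such sets exist by
Zorn's lemma, and their elements will be called left minimal means. If
$m$ is left minimal then so is $gmh$ for all $g, h \in G$, because left
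and right translations commute. Right minimal sets and means are defined
similarly.

\begin{lemma} \label{prox}
Let $m_1, m_2$ belong to a left minimal set $\cK$, and let $B$ be a
bounded function from $G$ to a Hilbert space. Then
$$\inf_{g \in G} \Vert \widehat{B}(g m_1) - \widehat{B}(g m_2) \Vert
= 0 .$$
\end{lemma}

\begin{proof}
Let $r = \sup_{m \in \cK} \Vert \widehat{B}(m) \Vert$ and
$m_0 = (m_1 + m_2)/2$. By minimality $\cK$ is the closed convex hull of
$G m_0$. Since $m \mapsto \Vert \widehat{B}(m) \Vert$ is convex and
weak* lower semicontinuous, $r = \sup_g \Vert \widehat{B}(g m_0) \Vert$.
The parallelogram law gives
$\Vert \widehat{B}(g m_1) - \widehat{B}(g m_2) \Vert^2
\leq 4 r^2 - 4 \Vert \widehat{B}(g m_0) \Vert^2$, and the result
follows.
\end{proof}

For a mean $m$ let $\cH_m$ be the Hilbert space obtained, by separation
and completion, from the bounded functions $G \to L^2(N)$ with the inner
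product $\int \langle f(t) , f'(t) \rangle \, dm(t)$. Let $\cH_m^0$ be
the closure in $\cH_m$ of the functions $\rho \, y(\cdot) \rho$ with
$y \in \ell^\infty(G,N)$. Let $P_m$ be the projection onto $\cH_m^0$,
and put $|f|_m = \Vert P_m f \Vert$. (The singular part mentioned in the
introduction is $f - P_m f$.) Thus
\begin{equation} \label{sup}
|f|_m^2 \; = \; \sup_{y \in \ell^\infty(G,N)} \int
\left( 2 \re \tr( y(t)^* \rho f(t) \rho )
- \Vert \rho y(t) \rho \Vert_2^2 \right) dm(t).
\end{equation}
It follows that $|f(g \, \cdot \, h)|_m = |f|_{gmh}$ for $g, h \in G$.

We also need the following semicontinuity property. Suppose that a net
of means $m_i$ converges weak* to $m$, and that $f_i, f$ are bounded
functions $G \to L^2(N)$ with
$\sup_t \Vert \rho (f_i(t) - f(t)) \rho \Vert_1 \to 0$. Then
\begin{equation} \label{lsc}
|f|_m^2 \; \leq \; \liminf_i \int \Vert f_i(t) \Vert_2^2 \, dm_i(t).
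\end{equation}
Indeed, fix $y$. The integrand in (\ref{sup}) for $f_i$ is at most
$\Vert f_i(t) \Vert_2^2$, and it converges uniformly to the integrand
for $f$.

The next result is the main step.

\begin{proposition} \label{inv}
Let $f \in \cF$, and let $F_n$ be a $1/n$-truncation of $f$. Then
$|f|_m$ has the same value for all left minimal means $m$. Moreover, for
each such $m$,
\begin{equation} \label{unif}
\sup_{s \in G} \; \Vert P_m f(s \, \cdot) - F_n(s, \cdot) \Vert_{\cH_m}
\; \longrightarrow \; 0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $A_n, B_n$ be the functions associated with $F_n$ in Lemma
\ref{trunc} (3). For any mean $m$ and any $s \in G$, the function
$F_n(s,\cdot)$ lies in $\cH^0_m$. Expanding the square and using Lemma
\ref{trunc} (2), we get
\begin{equation} \label{bessel}
0 \; \leq \; \Vert P_m f(s \, \cdot) - F_n(s, \cdot) \Vert^2 \; \leq \;
|f|_{sm}^2 - \int \Vert F_n(s,t) \Vert_2^2 \, dm(t).
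\end{equation}

First we show that $|f|_m$ is constant on a left minimal set $\cK$. Let
$m_1, m_2 \in \cK$. By Lemma \ref{prox}, for each $n$ there is
$g_n \in G$ such that
$$\Vert \widehat{B_n}(g_n m_1) - \widehat{B_n}(g_n m_2) \Vert \;
\sup_s \Vert A_n(s) \Vert \; \leq \; 1/n .$$
Put $f_n(t) = F_n(g_n^{-1}, g_n t)$. Then
$\Vert \rho (f_n(t) - f(t)) \rho \Vert_1 \leq 1/n$ for all $t$, and
\begin{align*}
\int \Vert f_n(t) \Vert_2^2 \, dm_1(t)
& = \langle A_n(g_n^{-1}) , \widehat{B_n}(g_n m_1) \rangle \\
& \leq \langle A_n(g_n^{-1}) , \widehat{B_n}(g_n m_2) \rangle + 1/n
\; \leq \; |f|_{m_2}^2 + 1/n .
\end{align*}
The last inequality is (\ref{bessel}) with $s = g_n^{-1}$ and
$m = g_n m_2$. By (\ref{lsc}) we obtain $|f|_{m_1} \leq |f|_{m_2}$.
Interchanging $m_1$ and $m_2$ gives equality.

Next fix $m \in \cK$. We claim that
\begin{equation} \label{conv}
\int \Vert F_n(s,t) \Vert_2^2 \, dm(t) \; \longrightarrow \; |f|_m^2
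\qquad \mbox{uniformly in } s \in G.
\end{equation}
By (\ref{bessel}) and the last paragraph, the integral is at most
$|f|_m^2$. Suppose that for some $\epsilon > 0$ and infinitely many $n$
there is a point $s = s_n$ at which it is less than
$|f|_m^2 - \epsilon$. Pass to a subnet along which $s_n m$ converges, to
$m_0 \in \cK$ say. Applying (\ref{lsc}) to the means $s_n m$ and the
functions $t \mapsto F_n(s_n, s_n^{-1} t)$ gives
$|f|^2_{m_0} \leq |f|_m^2 - \epsilon$. This contradicts the last
paragraph. So (\ref{conv}) holds, and (\ref{unif}) follows from
(\ref{bessel}).

Finally, the properties (1)--(3) of Lemma \ref{trunc} treat $s$ and $t$
symmetrically. Hence if $m'$ is a right minimal mean, the same argument
shows that $\int \Vert F_n(s,t) \Vert_2^2 \, dm'(s) \to |f|^2_{m'}$
uniformly in $t$. Integrating this with respect to $m$, and (\ref{conv})
with respect to $m'$, we find that
$$|f|_m^2 \; = \; \lim_n \,
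\langle \widehat{A_n}(m') , \widehat{B_n}(m) \rangle
\; = \; |f|_{m'}^2 .$$
The right side does not depend on $m$ or on $\cK$.
\end{proof}

From now on we fix a left minimal mean $m$, and define
$$\cH \; = \; \overline{P_m \cF} \; \subset \; \cH_m^0 .$$
We describe three actions on this space.

Pointwise left multiplication is a *-representation of $N$ on $\cH_m$.
It leaves $\cH_m^0$ invariant, since for $b \in N$ the element $b \rho$
is a limit in $L^4(N)$ of elements of $\rho N$. Hence it commutes with
$P_m$. For $b, y \in N$ we have
$$\Vert b \rho y \rho \Vert_2 \leq \Vert b \rho \Vert_4 \Vert y \Vert,
\qquad
\Vert b \rho \Vert_4^2 \leq \Vert b \Vert \, \Vert b \rho^2 \Vert_2 .$$
So the representation on $\cH_m^0$ is strongly continuous on bounded
sets, and is therefore normal. The subspace $\cH$ is invariant under
$N_a$, and hence under $N$.

For $x \in M$ and $f \in \cF$ put
$$\lambda(x) P_m f = P_m f(x \, \cdot), \qquad
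\mu(x) P_m f = P_m f(\cdot \, x).$$
If $x \in G$, then Proposition \ref{inv} shows that these formulae
define unitaries on $\cH$. Since each $f$ is linear and $G$ spans $M$,
they define bounded operators for all $x \in M$. It follows that
$\lambda$ is a unital *-antihomomorphism and $\mu$ is a unital
*-homomorphism. Both are normal, because $\Vert \lambda(x) P_m f \Vert$
and $\Vert \mu(x) P_m f \Vert$ are at most $C_f \Vert x \Vert_2$ for a
constant $C_f$. They commute with each other and with $N_a$, and hence
with $N$.

By a {\em subbimodule} of $\cH$ we mean a closed subspace $\cL$ which is
invariant under $N$ and $\lambda(M)$. As a left $N$-module we may
identify $\cL$ with $e L^2(N_I) p$ for a projection $p \in N_I$. There
is then a normal unital *-homomorphism $\theta : M \to p N_I p$ with
$$\lambda(x) \zeta \; = \; \zeta \, \theta(x),
\qquad \zeta \in \cL, \; x \in M .$$

\begin{proposition} \label{cent}
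Let $\cL$ be a nonzero subbimodule of $\cH$, with $p$ and $\theta$ as
above. Then there is a nonzero positive $h \in p L^2(N_I) p$ which
commutes with $\theta(M)$.
\end{proposition}

\begin{proof}
Let $Q$ be the projection of $\cH_m$ onto $\cL$. It commutes with $N$,
and its restriction to $\cH$ commutes with $\lambda(M)$. Choose
$f \in \cF$ such that $\zeta = Q P_m f$ has norm one. By (\ref{unif})
there is a truncation $F(s,t) = \rho \, a(s) b(t) \rho$ of $f$ with
\begin{equation} \label{half}
\Vert \zeta \theta(s) - Q F(s, \cdot) \Vert \; \leq \; 1/2,
\qquad s \in G.
\end{equation}
Let $B$ be as in Lemma \ref{trunc}, and put
$B_0 = \widehat{B}(m) \in L^2(N_I)_+$. For $x \in e L^4(N_I)$ we have
$$\Vert x \, b(\cdot) \rho \Vert^2_{\cH_m}
= \int \tr(x^* x B(t)) \, dm(t) = \Vert x B_0^{1/2} \Vert_2^2 .$$
Thus $x B_0^{1/2} \mapsto Q(x \, b(\cdot) \rho)$ is a well defined
contractive left $N$-module map from a submodule of $e L^2(N_I)$ into
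$\cL \subset e L^2(N_I)$. Extend it by continuity, and by zero on the
orthogonal complement. It is then the right multiplication by some
$z \in N_I$. With $w = B_0^{1/2} z \in L^4(N_I)$ we get
$$Q F(s, \cdot) \; = \; \rho \, a(s) \, w , \qquad s \in G.$$
By polar decomposition write $\zeta = \zeta_1 \zeta_2$, where
$\zeta_1, \zeta_2 \in L^4(N_I)$ have norm one. By (\ref{half}) and
H\"older's inequality,
$$1/2 \; \leq \; |\langle \zeta \theta(s) , \rho a(s) w \rangle|
\; = \; |\tr( \zeta_2 \theta(s) w^* \, a(s)^* \rho \zeta_1 )|
\; \leq \; \Vert a(s) \Vert \, \Vert \zeta_2 \theta(s) w^* \Vert_2 .$$
Since $a$ is bounded, there is $c > 0$ such that
$$\langle \theta(s) w^* w \theta(s)^* , \zeta_2^* \zeta_2 \rangle
\; \geq \; c , \qquad s \in G.$$
Hence the closed convex hull of
$\{ \theta(s) w^* w \theta(s)^* : s \in G \}$ in $p L^2(N_I) p$ does not
contain $0$. Let $h$ be its unique element of minimal norm. Then $h$ is
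positive, and by uniqueness $\theta(s) h \theta(s)^* = h$ for all
$s \in G$.
\end{proof}

\section{Banach-Stone theorems for complete isomorphisms.}

To get a homomorphism, it is enough that the map be bounded below on the
unitaries.

\begin{theorem} \label{local}
Let $M$ be a $W^*$-algebra with a faithful normal tracial state, and let
$N$ be any $W^*$-algebra. Suppose that $T : M_* \to N_*$ is completely
bounded, and that $\Vert T(g) \Vert_1 \geq c > 0$ for all unitaries
$g \in M$. Then $M z \preceq N$ for some nonzero central projection
$z \in M$.
\end{theorem}

\begin{proof}
Let $d$ be as in Lemma \ref{fact} (2), with support $q$. By (\ref{dom})
the range of $T$ lies in $q L^1(N) q = (qNq)_*$. Replacing $N$ by $qNq$,
we may suppose that $d$ has support $1$. By Lemma \ref{fact} (1) and (3)
we then have $T = \rho \, \eta(\cdot) \rho$ with $\eta \in \cF$.

For $g \in G$ choose a contraction $y(g) \in N$ with
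$\tr(y(g)^* T(g)) \geq c$. The function $\rho \, y(\cdot) \rho$ lies in
the unit ball of $\cH_m^0$, and its inner product with $\eta$ is at
least $c$. So $P_m \eta \neq 0$, and $\cH \neq 0$.

Apply Proposition \ref{cent} to $\cL = \cH$, and let $r$ be the support
of $h$. Then $\pi(x) = \theta(x) r$ defines a normal unital
*-homomorphism $M \to r N_I r$. Its kernel is $M(1-z)$ for a nonzero
central projection $z$. Its range lies in the centralizer of the
faithful normal positive functional $\tr(h^2 \, \cdot)$ on $r N_I r$. By
Takesaki's theorem \cite{Ta} there is a normal conditional expectation
$\Phi$ from $r N_I r$ onto $\pi(M)$. The restriction $\pi_0$ of $\pi$ to
$Mz$, and $E(y) = \pi_0^{-1}(\Phi(r y r))$, are the required maps.
\end{proof}

\begin{theorem} \label{main}
Let $M$ be a semifinite $W^*$-algebra and let $N$ be any $W^*$-algebra.
The following are equivalent, where in each of {\rm (i)--(iv)} the words
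`for some Hilbert space $H$' are understood:
\begin{itemize}
\item [(i)] there is a complete isometry of $M_*$ into
$(N \wt B(H))_*$,
\item [(ii)] there is a complete isomorphism of $M_*$ into
$(N \wt B(H))_*$,
\item [(iii)] there is a completely bounded map
$M_* \to (N \wt B(H))_*$ which is bounded below,
\item [(iv)] there is a normal completely bounded linear map from
$N \wt B(H)$ onto $M$,
\item [(v)] $M \preceq N$.
\end{itemize}
\end{theorem}

\begin{proof}
If $\pi$ and $E$ are as in the definition of (v), then $E_*$ is a
complete contraction with the completely contractive left inverse
$\pi_*$. So (v) implies (i). Clearly (i) $\Rightarrow$ (ii)
$\Rightarrow$ (iii), and (iii) is equivalent to (iv) by duality.

Before proving the remaining implication, note that $\preceq$ is
transitive, as one sees by tensoring $\pi$ and $E$ with an identity map.
Also, if $M_i \preceq N$ for all $i$ then $\prod_i M_i \preceq N$. This
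is because $\prod_i (N \wt B(H_i))$ is the range of a normal conditional
expectation on $N \wt B(\oplus_i H_i)$.

Now let $v$ be a map as in (iv). Take a maximal orthogonal family
$(z_i)$ of nonzero central projections of $M$ with $M z_i \preceq N$. It
suffices to show that $\sum_i z_i = 1$. If not, choose a nonzero
projection $q \leq 1 - \sum_i z_i$ on which a faithful normal semifinite
trace of $M$ is finite. Then $q v(\cdot) q$ is a normal completely
bounded map onto $qMq$, so its preadjoint is bounded below. By Theorem
\ref{local} there is a nonzero central projection $q'$ of $qMq$ with
$q' M q' \preceq N \wt B(H) \preceq N$. Let $z'$ be the central support
of $q'$ in $M$. Then $M z'$ is *-isomorphic to a corner of
$q' M q' \wt B(K)$ for some Hilbert space $K$. Hence $M z' \preceq N$,
which contradicts maximality.
\end{proof}

{\bf Remarks.} 1. The range of the map in (iii) is not assumed to be
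complemented, and its inverse is not assumed to be completely bounded.
The theorem shows that there is another embedding with both of these
properties, with constant one.

2. For $C^*$-algebras the theorem reads as follows. Suppose that $A$ is
the image of $B$ under a completely bounded linear map, and that
$\sigma$ is a representation of $A$ with $\sigma(A)''$ semifinite. Then
$\sigma(A)'' \preceq B^{**}$.

\vspace{3 mm}

We turn to factors. For a II$_1$ factor $N$ and $t > 0$, recall that
$N^t = q (N \wt B(\ell^2)) q$, where $q$ is a projection of trace $t$. A
II$_1$ factor $M$ is said to {\em embed stably} in $N$ if there is a
normal unital *-homomorphism $M \to N^t$ for some $t$.

\begin{corollary} \label{two}
For {\rm II}$_1$ factors $M$ and $N$, the conditions of Theorem
\ref{main} are also equivalent to each of:
\begin{itemize}
\item [(vi)] $M$ embeds stably in $N$,
\item [(vii)] $M_*$ embeds completely isomorphically in the direct sum
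of finitely many copies of $N_*$.
\end{itemize}
\end{corollary}

\begin{proof}
Given (v), the algebra $\pi(M)$ lies in the multiplicative domain of
$E$. So the density of the state $\tau \circ E$, with respect to the
trace of $N \wt B(H)$, commutes with $\pi(M)$ and is supported under
$\pi(1)$. It has a nonzero spectral projection $q \leq \pi(1)$ of finite
trace, and $x \mapsto \pi(x) q$ gives (vi). Given (vi), the trace
preserving conditional expectation embeds $M_*$ in $(N^t)_*$, and so in
$M_n(N)_*$ for $n \geq t$. The latter is completely isomorphic to the
sum of $n^2$ copies of $N_*$. This gives (vii), which clearly implies
(ii).
\end{proof}

\begin{corollary} \label{class}
Let $M$ and $N$ be {\rm II}$_\infty$ factors with separable preduals.
The following are equivalent:
\begin{itemize}
\item [(i)] $M_*$ and $N_*$ are completely isomorphic,
\item [(ii)] each of $M_*$ and $N_*$ embeds completely isomorphically in
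the other,
\item [(iii)] each of $M$ and $N$ is *-isomorphic to a subfactor of the
other which is the range of a normal conditional expectation.
\end{itemize}
The same holds for two McDuff {\rm II}$_1$ factors.
\end{corollary}

\begin{proof}
Write $M = M_0 \wt B(\ell^2)$ and $N = N_0 \wt B(\ell^2)$ with
$M_0, N_0$ of type II$_1$. If (ii) holds, then $M_0$ embeds in some
$N_0^t$ by Corollary \ref{two}. Tensoring with $B(\ell^2)$ embeds $M$ in
$N$ with a normal expectation. By symmetry we have (iii).

That (iii) implies (i) is Pe{\l}czy\'nski's decomposition method, as in
\cite{Ar,HRS}. Put $X = M_*$ and $Y = N_*$. The algebra $\ell^\infty(M)$
embeds in $M$ with a normal expectation. So
$X \cong \ell^1(X) \oplus Z$ completely isomorphically for some $Z$, and
hence $X \cong X \oplus X$. Likewise $Y \cong Y \oplus Y$. By (iii) each
of $X, Y$ is completely complemented in the other. Therefore
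$X \cong X \oplus Y \cong Y$.

A McDuff factor $M$ satisfies $M \cong M \wt R$, where $R$ is the
hyperfinite II$_1$ factor. So $M^t \cong M$ for all $t$, and
$\ell^\infty(M)$ embeds in $M$. Thus the same proof applies.
\end{proof}

For a discrete group $\Gamma$ let $L(\Gamma)$ be its von Neumann
algebra, and $A(\Gamma) = L(\Gamma)_*$ its Fourier algebra. In the next
result $A(\Gamma)$ is regarded only as an operator space, and `embeds'
means `embeds completely isomorphically'.

\begin{corollary} \label{fourier} \mbox{}
\begin{itemize}
\item [(1)] If $A(\Gamma_1)$ embeds in $A(\Gamma_2)$, then the
Cowling-Haagerup constants satisfy
$\Lambda(\Gamma_1) \leq \Lambda(\Gamma_2)$. In particular, for a lattice
$\Gamma$ in $Sp(n,1)$ with $n \geq 2$, the complete isomorphism class of
$A(\Gamma)$ determines $n$.
\item [(2)] $A(\mathbb{F}_2 \times \mathbb{F}_2)$ does not embed in
$A(\mathbb{F}_2)$.
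\item [(3)] There is a family of continuum many countable groups such
that the Fourier algebra of one member never embeds in that of another.
\end{itemize}
\end{corollary}

\begin{proof}
(1) The number $\Lambda(\Gamma)$ is the best constant in the weak*
completely bounded approximation property of $L(\Gamma)$, and it equals
$2n-1$ for lattices in $Sp(n,1)$ \cite{CH}. This constant is unchanged
on tensoring with $B(H)$. So it is monotone for $\preceq$, and Theorem
\ref{main} applies.

(2) By Ozawa's theorem \cite{Oz2}, $L(\mathbb{F}_2)$ is solid, and hence
so are its amplifications. That is, in these algebras every diffuse
subalgebra has injective relative commutant. So none of them contains
$L(\mathbb{F}_2) \wt L(\mathbb{F}_2)$. Now use Corollary \ref{two}.

(3) Popa and Vaes \cite{PV} assign to each countably infinite group
$\Gamma$ a countable icc group $H_\Gamma$, in such a way that
$L(H_{\Gamma_1})$ embeds stably in $L(H_{\Gamma_2})$ if and only if
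$\Gamma_1$ is isomorphic to a subgroup of $\Gamma_2$. Take
$\Gamma = \oplus_{p \in S} \, \mathbb{Z}/p\mathbb{Z}$, where $S$ runs
through continuum many infinite sets of primes none of which contains
another, and use Corollary \ref{two}.
\end{proof}

Next we remove the amplification for a class of factors. Say that a
II$_1$ factor $M$ has {\em only trivial self-embeddings} if, whenever
$\theta : M \to M^t$ is a normal unital *-homomorphism, $t$ is an
integer and $\theta$ is unitarily conjugate to the diagonal embedding
$x \mapsto 1_t \otimes x$. Equivalently, every Hilbert $M$-$M$-bimodule
of finite left dimension is a multiple of $L^2(M)$. The second
formulation shows that the property passes to amplifications of $M$.
Factors with this property and with separable predual are constructed in
\cite{PV}.

\begin{proposition} \label{shrink}
Let $M$ be a {\rm II}$_1$ factor with only trivial self-embeddings, and
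let $q \neq 1$ be a projection in $M$. Then no completely bounded map
$M_* \to (qMq)_*$ is bounded below.
\end{proposition}

\begin{proof}
We use Section 2 with $N = M$, taking $d$ to be the density of $\tau$.
Thus we work in the tracial $L^p$ spaces, and $\rho = 1$. The plan is to
compute $\cH$, and then to use the finiteness of $M \wt M^{\rm op}$.

For $x \in M$ let $B(t) = t x t^* \in L^2(M)$. Then
$\widehat{B}(g m') = g \widehat{B}(m') g^*$ for every mean $m'$. So the
norm in Lemma \ref{prox} is independent of $g$, and is therefore zero.
Taking $m_1 = m$ and $m_2 = sm$, for $s \in G$, shows that
$\widehat{B}(m)$ is central. Hence
$\int t x t^* \, dm(t) = \tau(x) 1$. For $a, b \in M$ the map
$t \mapsto a t b$ is admissible and lies in $\cH_m^0$, and we now have
$$\int \langle a t b , a' t b' \rangle \, dm(t)
\; = \; \tau(a'^* a) \, \tau(b b'^*).$$
So there is an isometry $U : L^2(M \wt M^{\rm op}) \to \cH$ taking
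$a \otimes b$ to the function $t \mapsto atb$. Its range $\cE$ is
invariant under $N$, $\lambda(M)$ and $\mu(M)$. Under $U$, the operator
$\lambda(x) \mu(x')$ corresponds to right multiplication by
$x \otimes x'$.

We claim that $\cE = \cH$. If not, apply Proposition \ref{cent} to
$\cL = \cH \ominus \cE$. The element $h$ has a nonzero spectral
projection $r \leq p$ of finite trace, which commutes with $\theta(M)$.
Then $e L^2(N_I) r$ is a nonzero subbimodule of $\cL$ of finite left
dimension. By hypothesis it contains a copy of $L^2(M)$. So there is a
unit vector $\omega \in \cL$ with
$$\lambda(s) \omega = s \omega, \qquad s \in G.$$
Let $\epsilon = 1/10$. Choose $f \in \cF$ and $y \in \ell^\infty(G,M)$
such that both $P_m f$ and $y$ are within $\epsilon$ of $\omega$ in
$\cH^0_m$. With $f(st) = \alpha(s) \beta(t)$, consider the kernel
$$\kappa(s,t) = \langle f(st) , s \, y(t) \rangle
= \langle s^* \alpha(s) , \, y(t) \beta(t)^* \rangle .$$
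The second expression shows that its two iterated integrals agree. For
fixed $s$,
$$\re \int \kappa(s,t) \, dm(t)
= \re \langle \lambda(s) P_m f , s y \rangle
\; \geq \; 1 - \epsilon (2 + \epsilon).$$
For fixed $t$, the function $s \mapsto s \, y(t)$ is
$U(1 \otimes y(t))$, which is orthogonal to $\mu(t) \omega$. Therefore
$$\Big| \int \kappa(s,t) \, dm(s) \Big|
= |\langle \mu(t) P_m f , U(1 \otimes y(t)) \rangle|
\; \leq \; \epsilon \Vert y(t) \Vert_2 .$$
Integrating each of these once more gives
$1 - \epsilon(2 + \epsilon) \leq \epsilon (1 + \epsilon)$, which is
false. This proves the claim.

Now suppose that $T : L^1(M) \to q L^1(M) q \subset L^1(M)$ is
completely bounded and bounded below. Let $d_0$ be the density given for
$T$ by Lemma \ref{fact} (2). Put $c = (1 + d_0)^{1/2} \in L^2(M)$ and
$f(x) = c^{-1} T(x)$. Since $c^{-1}$ and $c^{-1} d_0^{1/2}$ are
contractions, (\ref{dom}) gives
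$\Vert f(x) \Vert_2 \leq C \Vert x \Vert_2$, and Lemma \ref{fact} (1)
shows that $f \in \cF$. For any $c_0 \in M$ we have
$$\Vert T(x) \Vert_1 \leq \Vert c - c_0 \Vert_2 \Vert f(x) \Vert_2
+ \Vert c_0 \Vert \, \Vert f(x) \Vert_1 .$$
As $T$ is bounded below, for each $\delta > 0$ there is thus a constant
$C_\delta$ with
\begin{equation} \label{lower}
\Vert x \Vert_1 \; \leq \; \delta \Vert x \Vert_2
+ C_\delta \Vert f(x) \Vert_1, \qquad x \in M.
\end{equation}

By the claim, $P_m f = U(z)$ for some $z \in L^2(M \wt M^{\rm op})$.
Pointwise right multiplication by $q$ commutes with $P_m$ and fixes $f$.
Under $U$ it corresponds to left multiplication by $1 \otimes q$. So
$z = (1 \otimes q) z$, and the left support of $z$ is not $1$. Since
$M \wt M^{\rm op}$ is finite, the right support of $z$ is not $1$
either. Thus $z k = 0$ for some nonzero projection $k$.

By Kaplansky's theorem there are contractions $k_n$ in the algebraic
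tensor product with $\Vert k_n - k \Vert_2 \to 0$. Then also
$\Vert z k_n \Vert_2 \to 0$. If $k_n = \sum_i a_i \otimes b_i$, put
$x_n(t) = \sum_i a_i t b_i$. We have
$$P_m (f \circ x_n) = \sum_i \lambda(a_i) \mu(b_i) P_m f
= U(z k_n) \; \longrightarrow \; 0 .$$
Every bounded function $\varphi : G \to L^2(M)$ satisfies
$\int \Vert \varphi(t) \Vert_1 \, dm(t) \leq |\varphi|_m$, as one sees
by pairing it with the partial isometries from the polar decompositions
of its values. Hence $\int \Vert f(x_n(t)) \Vert_1 \, dm(t) \to 0$. Also
$\int \Vert x_n(t) \Vert_2 \, dm(t) \leq \Vert k_n \Vert_2 \leq 1$. So
(\ref{lower}) gives $\int \Vert x_n(t) \Vert_1 \, dm(t) \to 0$.
Consequently
$$\langle U(k) , y \rangle = \lim_n \, \langle x_n , y \rangle = 0,
\qquad y \in \ell^\infty(G,M).$$
Since $U(k) \in \cH_m^0$, this forces $k = 0$, a contradiction.
\end{proof}

\begin{theorem} \label{bs}
Let $M$ be a {\rm II}$_1$ factor with only trivial self-embeddings, and
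let $N$ be any factor. The following are equivalent:
\begin{itemize}
\item [(i)] $M$ and $N$ are *-isomorphic,
\item [(ii)] $M_*$ and $N_*$ are completely isomorphic,
\item [(iii)] there are completely bounded maps $M_* \to N_*$ and
$N_* \to M_*$ which are bounded below.
\end{itemize}
\end{theorem}

\begin{proof}
Only (iii) $\Rightarrow$ (i) needs proof. By Proposition \ref{shrink}
applied to $M^t$, if a completely bounded map $(M^t)_* \to (M^s)_*$ is
bounded below then $t \leq s$.

Suppose that $N$ is not finite. Then $N \cong M_2(N)$, and (iii) gives
completely bounded maps
$$M_2(M)_* \longrightarrow M_2(N)_* \cong N_* \longrightarrow M_*$$
which are bounded below. This contradicts the last paragraph. So $N$ is
finite, and being infinite dimensional it is of type II$_1$.

By Corollary \ref{two}, each of $M$ and $N$ embeds stably in the other.
Amplifying the second embedding, we get normal unital *-homomorphisms
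$M \to N^s \to M^n$ for some $s, n > 0$. By hypothesis $n$ is an
integer, and we may assume that the composite is the diagonal embedding.
Thus $N^s$ is *-isomorphic to a factor lying between $1 \otimes M$ and
$M_n(\mathbb{C}) \otimes M$. Every intermediate $W^*$-algebra has the
form $D \otimes M$ with $D \subset M_n(\mathbb{C})$ \cite{GK}. Here $D$
must be a full matrix algebra. Hence $N \cong M^t$ for some $t > 0$. By
(iii) and the first paragraph, $t = 1$.
\end{proof}

Our last application concerns arbitrary $C^*$-algebras, and has no
hypothesis of normality or semifiniteness. Recall that a $C^*$-algebra
is QWEP if it is a quotient of one with the weak expectation property.
We use the following facts from \cite{Ki1,Oz1}. A $C^*$-algebra is QWEP
if and only if its second dual is. The property passes to direct sums,
to corners, to ranges of conditional expectations (normal or not), and
from a $W^*$-algebra $N$ to $N \wt B(H)$. In particular, if
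$M \preceq N$ and $N$ is QWEP, then so is $M$.

\begin{corollary} \label{qwep}
Let $v : B \to A$ be a completely bounded linear surjection between
$C^*$-algebras. If $B$ is QWEP then so is $A$. In particular, QWEP is
invariant under complete isomorphisms of $C^*$-algebras.
\end{corollary}

\begin{proof}
Suppose first that $A$ is a semifinite $W^*$-algebra. Then $v$ extends
to a normal completely bounded surjection $B^{**} \to A$. By Theorem
\ref{main} we have $A \preceq B^{**}$, and so $A$ is QWEP.

In general write $A^{**} = M_1 \oplus M_2$, with $M_1$ semifinite and
$M_2$ of type III. Both summands are completely bounded images of the
QWEP algebra $B^{**}$. So $M_1$ is QWEP by the first paragraph. Let $P$
be the crossed product of $M_2$ by a modular group. Then $P$ is
semifinite, and it is the fixed point algebra of an action of
$\mathbb{R}$ on $M_2 \wt B(L^2(\mathbb{R})) \cong M_2$. In turn, $M_2$
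is the fixed point algebra of the dual action of $\mathbb{R}$ on $P$
(see \cite{Ta}). Averaging these actions with an invariant mean on
$\mathbb{R}$ gives conditional expectations onto both fixed point
algebras. The first shows that $P$ is a completely bounded image of
$B^{**}$, and so is QWEP. The second then shows that $M_2$ is QWEP.
\end{proof}

A II$_1$ factor with separable predual is QWEP exactly when it embeds in
an ultrapower of $R$ \cite{Ki1}, and by \cite{JNVWY} some do not. Such a
factor is therefore not a completely bounded linear image of any $B(H)$.
Equivalently, its predual admits no completely bounded map into
$B(H)^*$ which is bounded below.

\begin{example} \label{ex}
We end by showing that two features of the theorems cannot be avoided.

First, one cannot replace embeddings of the preduals by embeddings of
the algebras. Let $M \subset B(\ell^2)$ be a noninjective II$_1$ factor,
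and let $P_n$ be the projection onto the first $n$ coordinates. Then
$x \mapsto (P_n x P_n)_n$ is a normal complete isometry from $M$ into
$\prod_n M_n(\mathbb{C}) \subset R$. But $M \preceq R$ is false, since
it would make $M$ injective.

Second, the amplification is needed in Theorem \ref{main}, and $N$ must
be a factor in Theorem \ref{bs}. Let $M$ have only trivial
self-embeddings, and let $N$ be the direct sum of four copies of
$M^{1/2}$. Listing the entries of a $2 \times 2$ matrix gives a normal
complete isomorphism of $M$ onto $N$. Yet there is no nonzero normal
*-homomorphism $M \to N$, since it would embed $M$ in $M^t$ for some
$t \leq 1/2$.
\end{example}

\end{document}
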